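\documentclass[twocolumn,pre,floatfix]{revtex4}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newenvironment{pf}{\emph{Proof.}}{\hfill$\square$\medskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\av}[1]{\left[#1\right]_{\rm av}}

\begin{document}

\title{Weak random fields disorder a frustrated Ising ferromagnet:\\
Rigorous bounds near the multicritical point}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}

A three-dimensional Ising ferromagnet withstands weak random fields.
Andresen, Katzgraber, and Schechter argued from simulations and droplet
scaling that competing interactions make the disordering field much
smaller than the couplings near the end of the ferromagnetic phase. We
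prove statements of this kind for Gaussian nearest-neighbor couplings and
Gaussian fields on the hypercubic lattice, with no assumption about the
spin-glass phase. Let $J$ be the width of the bond distribution and $J_*$
its critical value on the Nishimori line. If an arbitrarily small
fraction of the bonds is missing, a random field larger than
$C(J_*-J)^{1/4}$ destroys ferromagnetic order at every temperature, and
order is confined to a temperature window of width at most
$C(J_*-J)^{1/2}$. Without missing bonds we prove a finite-size version
that is weaker by powers of the logarithm of the system size. With or
without missing bonds, the ground state of the infinite system loses its
magnetization strictly before $J_*$, at every field strength. In zero
field this proves that the phase diagram of the Gaussian
Edwards-Anderson model is reentrant in every dimension $d\ge2$.

\end{abstract}

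\maketitle

\section{Introduction}

Quenched disorder enters an Ising magnet either through its couplings, as
in the Edwards-Anderson model \cite{edwards:75}, or through local fields
\cite{imry:75}. When all couplings are ferromagnetic, the role of a
random field is well understood. It removes long-range order in two
dimensions however weak it is \cite{aizenman:90}, while in three
dimensions order survives a weak field \cite{bricmont:88,ding:24a} at
every temperature below the critical one \cite{ding:24b}. When the
couplings compete, the standard correlation inequalities fail, and
information has come mainly from mean-field and renormalization-group
calculations \cite{soares:94,migliorini:98} and from simulations.

Both kinds of disorder are present in the dilute dipolar magnet
${\rm LiHo}_x{\rm Y}_{1-x}{\rm F}_4$ in a transverse field
\cite{silevitch:07}. To explain its behavior, Andresen \emph{et
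al.}~\cite{andresen:13} proposed that a ferromagnet close to a spin-glass
phase is disordered by a field much weaker than its interactions.
Andresen, Katzgraber, and Schechter \cite{andresen:17} then found the
same effect numerically on the cubic lattice, for Gaussian couplings of
mean $J_0=1$ and width $J$. In their simulations the ferromagnetic (FM)
phase ends at $J\approx1.65$, and at $J=1.60$ a field between $0.3$ and
$0.4$ disorders it at all temperatures. At zero temperature they found
the slightly smaller threshold $J_c=1.63(1)$ and fitted the critical
field to $(J^{-1}-J_c^{-1})^{0.466}$. This exponent comes from the
droplet picture, and the ground-state data are for linear sizes
$L\le10$.

The main rigorous constraint on this part of the phase diagram is
Nishimori's gauge inequality \cite{nishimori:81,nishimori:01}; see
Ref.~\cite{sun:26} for a recent general form. It excludes FM order for
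$J>J_*$, where $J_*$ locates the transition on the Nishimori line, usually
identified with the multicritical point. Because the bound depends on
neither field nor temperature, it cannot show that either of them moves
the phase boundary. A field instability has been derived for a model with
correlated disorder, on the assumption of field chaos
\cite{nishimori:25}. Even in zero field the shape of the boundary has
been in question. It was conjectured to be vertical below the
multicritical point \cite{nishimori:86,kitatani:92}, whereas simulations
find it weakly reentrant \cite{wang:03,picco:06,thomas:11,ceccarelli:11},
as does a bifurcation analysis on the Bethe lattice \cite{carlson:90}.
The closest rigorous work is by Pei \cite{pei:26}, who proved that the
boundary is vertical in the Sherrington-Kirkpatrick model and gave
computer-assisted proofs of reentrance for mean-field $p$-spin models and
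for one specially decorated planar lattice. That work leaves hypercubic
lattices open.

Here we prove a strict form of the gauge inequality on the hypercubic
lattice in any dimension $d\ge2$. A random field, or a temperature off
the Nishimori line, lets one evaluate Nishimori's bound at a definitely
larger bond disorder. Three results follow. First, for the model of
Ref.~\cite{andresen:17} at zero temperature, FM order ends strictly
before $J_*$, uniformly in the field. This establishes the reentrance
seen there. Second, if a positive fraction of the bonds is removed,
however small, the field $H_c(J)$ above which there is no FM order at any
temperature satisfies
\begin{equation}
H_c(J)\le C\left(J^{-1}-J_*^{-1}\right)^{1/4}
\label{eq:main}
\end{equation}
as $J$ increases to $J_*$. Thus the disordering field tends to zero while
the interactions remain of order one. Both results hold in the
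thermodynamic limit. Third, for the undiluted model at positive
temperature we obtain a finite-size version of Eq.~(\ref{eq:main}), which
in three dimensions carries an extra factor $\ln L$. To our knowledge,
neither reentrance nor a vanishing bound on $H_c$ has been proved before
for independent competing couplings on these lattices.

Section~\ref{sec:model} defines the model. Section~\ref{sec:methods}
develops a comparison method and its zero-temperature and
finite-temperature ingredients. The theorems are stated and proved in
Sec.~\ref{sec:results}, and their scope is discussed in
Sec.~\ref{sec:discussion}. Three auxiliary estimates are collected in the
Appendix.

\section{Model}
\label{sec:model}

We study
\begin{equation}
\mathcal H=-\sum_{\langle i,j\rangle}J_{ij}S_iS_j-\sum_ih_iS_i ,
\qquad S_i=\pm1 ,
\end{equation}
on a periodic hypercubic lattice with $N=L^d$ sites, where $d\ge2$ and
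$L\ge8$ is a multiple of $4$. All random variables are independent. With
probability $p$ a coupling is Gaussian with mean $J_0>0$ and standard
deviation $J$; otherwise it is zero. The fields are centered Gaussians
with standard deviation $H_r$. Reference~\cite{andresen:17} treats $d=3$
and $p=1$. We use the dimensionless couplings $x_{ij}=J_{ij}/J$, fields
$y_i=h_i/J$, and parameters
\begin{equation}
\lambda=J_0/J,\qquad \beta=J/T,\qquad H=H_r/J .
\end{equation}
Zero temperature means $\beta\to\infty$ at fixed $L$.

With $m=N^{-1}\sum_iS_i$, let
\begin{equation}
M_L(\lambda,\beta,H)=\av{\langle m^2\rangle} ,
\end{equation}
where the angular and square brackets are the thermal and disorder
averages. We call the system FM if $\limsup_{L\to\infty}M_L>0$. The
Nishimori line is $\beta=\lambda$, $H=0$. We write
$M_L^*(\lambda)=M_L(\lambda,\lambda,0)$ and measure the distance from the
line by
\begin{equation}
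\Delta=\min\left\{1,\;(\beta-\lambda)^2+H^4\right\} .
\end{equation}
The function $M_L^*$ is nondecreasing (Ref.~\cite{morita:04}; see also
Sec.~\ref{sec:gauge}). Hence there is a threshold $\lambda_*=J_0/J_*$,
depending on $d$ and $p$, such that the Nishimori line is FM for
$\lambda>\lambda_*$ and not for $\lambda<\lambda_*$. Standard arguments,
recalled in the Appendix, show that $\lambda_*>0$, and that
$\lambda_*<\infty$ when $p$ is equal or close to $1$. Statements about
$\lambda_*$ below apply to every $p$ for which it is finite.

Throughout, $\lambda$ lies in a fixed interval
$[\lambda_-,\lambda_+]\subset(0,\infty)$, and $p\ge p_0$ for a fixed
$p_0\in(0,1/2]$. The letters $c$ and $C$ denote positive constants that
depend only on $d$, $p_0$, and $\lambda_\pm$ and may change from line to
line. We put
\begin{equation}
H_0=2(2d)^3(1+\lambda_+),\qquad \beta_0=1/H_0 .
\label{eq:cutoffs}
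\end{equation}
There is no FM order if $H\ge H_0$ or $\beta\le\beta_0$ (see the
Appendix). We therefore assume $H\le H_0$ and $\beta\ge\beta_0$ in all
finite-size inequalities.

\section{Methods}
\label{sec:methods}

After a gauge transformation, the couplings are noisy observations of a
hidden configuration, and FM order implies that this configuration can be
partly recovered. We show that spin correlations can be computed after
some of the observations have been discarded. We then show that
discarding them costs at least as much as lowering $\lambda$ on every
bond. The second step follows the strategy of the enhancement argument of
Aizenman and Grimmett \cite{aizenman:91}, with a comparison of
polynomials in place of their local modification of pivotal
configurations.

We allow the slightly more general bond laws
\begin{equation}
P_\lambda(dx)=w(x)\,\phi(x-\lambda)\,dx+\rho_\lambda\,\delta_0(dx) ,
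\label{eq:law}
\end{equation}
where $\phi$ is the standard normal density, $w$ is even and independent
of $\lambda$, and $p_0\le w\le2$. Normalization fixes $\rho_\lambda$, and
we assume $\rho_\lambda\ge\rho\ge0$ on $[\lambda_-/2,\lambda_+]$. The
model of Sec.~\ref{sec:model} has $w=p$ and $\rho=1-p$. All constants are
uniform in $w$.

\subsection{Gauge transformation}
\label{sec:gauge}

We first recall the inference form of Nishimori's argument
\cite{nishimori:01,iba:99}. Let $\tau_i=\pm1$ be independent uniform
signs, and for a bond $e$ let $\tau_e$ be the product of its two end
signs. Replace $x_e$ by $x_e\tau_e$ and $y_i$ by $y_i\tau_i$. The new
fields have the same law as before and are independent of $\tau$ and of
the new couplings. Given $\tau$, the new couplings are independent with
laws
\begin{equation}
(1+t_e\tau_e)\,q_\lambda(dx_e),\qquad t_e=\tanh\lambda x_e ,
\label{eq:channel}
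\end{equation}
where
$q_\lambda(dx)=w(x)\phi(x)e^{-\lambda^2/2}\cosh(\lambda x)\,dx
+\rho_\lambda\delta_0(dx)$ is the even part of $P_\lambda$. We write $\E$
for the average over $\tau$ and the new variables.

Fix two sites $i,j$ and put $X=\tau_i\tau_j$. If $f$ denotes
$\langle S_iS_j\rangle$ computed from the new variables, gauge covariance
gives $\av{\langle S_iS_j\rangle}=\E[Xf]$. For any collection of data $D$
define
\begin{equation}
G(D)=\E\left[\E(X|D)^2\right] .
\end{equation}
By the Cauchy-Schwarz inequality, every function $g$ of $D$ with
$|g|\le1$ obeys
\begin{equation}
\left|\E[Xg]\right|\le\sqrt{G(D)} .
\label{eq:cs}
\end{equation}
If $D$ contains all couplings and fields, the conditional law of $\tau$
is the Gibbs measure with $\beta=\lambda$ and no field. Then
$G(D)=\E[X\,\E(X|D)]$ equals $\av{\langle S_iS_j\rangle}$ on the
Nishimori line, which we denote by $G_\lambda$. Averaging
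Eq.~(\ref{eq:cs}) over $i$ and $j$ gives the gauge inequality
\begin{equation}
M_L(\lambda,\beta,H)\le\sqrt{M_L^*(\lambda)} ,
\label{eq:nishimori}
\end{equation}
valid for all parameter values. Processing or discarding data cannot
increase $G$. For $w=p$, adding Gaussian noise to the nonzero couplings
and rescaling them lowers $\lambda$, so $G_\lambda$ and $M_L^*$ are
nondecreasing.

The next lemma gives the value of one more observation. Similar
single-bond computations underlie the information-percolation bounds of
Refs.~\cite{abbe:20,polyanskiy:20}.

\begin{lemma}
\label{lem:gain}
Let $\sigma$ be a product of hidden signs. Let $W$ be an observation
whose law, given $D$, $X$, and $\sigma$, is
$[1+\sigma\theta(W)]\,Q(dW)$, where $Q$ is a probability measure and
$|\theta|<1$. Put $\mu=\E(\sigma|D)$ and $\chi=\Cov(X,\sigma|D)$. Then
\begin{equation}
\E\left[\E(X|D,W)^2\big|D\right]
=\E(X|D)^2+\chi^2\!\int\frac{\theta^2\,dQ}{1+\mu\theta} .
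\label{eq:gain}
\end{equation}
Replacing $W$ by a function $Y$ of $W$ lowers the left side by at least
$\chi^2V/8$, where
\begin{equation}
V=\inf_g\int\left[\theta-g(Y)\right]^2dQ .
\label{eq:V}
\end{equation}
\end{lemma}

\begin{pf}
Given $D$, the law of $W$ is $(1+\mu\theta)Q$, and Bayes' rule gives
$\E(X|D,W)=\E(X|D)+\chi\theta/(1+\mu\theta)$. Squaring and using
$\int\theta\,dQ=0$ yields Eq.~(\ref{eq:gain}). The observation $Y$
satisfies the same hypothesis, with $\theta$ replaced by its conditional
mean given $Y$ under $Q$. The second derivative of
$\theta^2/(1+\mu\theta)$ is $2(1+\mu\theta)^{-3}\ge1/4$. The last claim
is therefore Jensen's inequality for the convex function
$\theta^2/(1+\mu\theta)-\theta^2/8$.
\end{pf}

\subsection{Comparison of local changes}

Choose a translate of the sublattice $4\mathbb Z^d$ that contains neither
$i$ nor $j$, and call its sites centers. For a center $v$, let $a$ and
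$b$ be its two neighbors along the first axis. The \emph{cell} at $v$
consists of the $2d$ couplings at $v$ and the fields $y_v$, $y_a$, $y_b$.
Different cells are disjoint. Bonds that belong to no cell are called
ordinary. To \emph{reduce} a cell is to replace it by a prescribed
function of its contents.

Fix $\lambda'\in[\lambda_-/2,\lambda]$. In a \emph{mixed data set}, some
cells are drawn with parameter $\lambda$ and then reduced, and every
remaining coupling is drawn with either $\lambda$ or $\lambda'$. These
choices are known to the observer, and $t_e$ is defined with the
parameter of the bond $e$. Let $R_v=v+\{-2,\dots,2\}^d$, and let $F_v$ be
the set of bonds with at least one end in $R_v$. Every bond has both ends
in some $R_v$, and $F_v$ contains no bond of another cell.

\begin{lemma}
\label{lem:local}
For every mixed data set and every center $v$ there is a number
$\alpha_v\ge0$, independent of the choices made for the cell at $v$ and
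the bonds of $F_v$, with the following properties.

(i) Let $e$ have both ends in $R_v$ and not belong to a reduced cell.
Switching its parameter between $\lambda$ and $\lambda'$ changes $G$ by
at most $C(\lambda-\lambda')\alpha_v$.

(ii) If $D_v$ is the data set with the cell at $v$ omitted, then
\[
\E\left[\Cov(X,\tau_a\tau_b|D_v)^2\right]\ge c\,\alpha_v .
\]

(iii) Let the cell at $v$ be unreduced, and let $D_{va}$ be the data set
with $x_{va}$ omitted. Let $\mathcal B_v$ be the event that
$|y_v|\le H_0$ and the other $2d-1$ couplings at $v$ have modulus at most
$1$. Then
\[
\E\left[1_{\mathcal B_v}\Cov(X,\tau_v\tau_a|D_{va})^2\right]
\ge c\,\alpha_v .
\]
\end{lemma}

\begin{pf}
Write $R=R_v$ and $F=F_v$, and let $\partial R$ be the set of bonds with
exactly one end in $R$. Let $\E'$ be the conditional average given all
data except the cell at $v$ and the couplings in $F$. Under $\E'$ the
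signs $\tau_R$ in $R$ are uniform and independent of the others, and the
law of $\tau$ is invariant under global reversal. For
$s\in\{\pm1\}^R$ put
\begin{align*}
Z_s&=\E'\Big[\prod_{e\in\partial R}(1+t_e\tau_e)\,\Big|\,\tau_R=s\Big],\\
Z^X_s&=\E'\Big[X\prod_{e\in\partial R}(1+t_e\tau_e)\,\Big|\,\tau_R=s\Big],
\end{align*}
where the $t_e$ are treated as free variables. Define
\[
\Phi(s)=Z^X_s/Z_s,\qquad \Omega_{ss'}=Z^X_sZ_{s'}-Z^X_{s'}Z_s .
\]
The function $\Phi$ is the conditional mean of $X$ given $\tau_R=s$ and
the data, whatever is observed inside $R$. The polynomials $Z_s$ and
$Z^X_s$ are even in $s$ and do not depend on $s_v$.

All polynomials in this proof have at most $|F|\le C$ variables and
degree at most two in each. Let $\|\cdot\|$ be the supremum norm on the
cube $|t_e|\le1$. Since the space of such polynomials has bounded
dimension, this norm is equivalent to the supremum norm and to the $L^2$
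norm on the \emph{small cube} $|t_e|\le\tanh(\lambda_-/2)$. We set
\[
A=\max_{s,s'}\|\Omega_{ss'}\|,\qquad \alpha_v=\E[A^2] .
\]

(i) By Eq.~(\ref{eq:gain}), the contribution of $e$ to $G$ is
$\E[\chi^2\Gamma_\lambda(\mu)]$ or $\E[\chi^2\Gamma_{\lambda'}(\mu)]$.
Here $\chi$ and $\mu$ refer to $\sigma=\tau_e$ and to the data without
$x_e$, and
\[
\Gamma_\lambda(\mu)=\int\frac{\tanh^2\lambda x}{1+\mu\tanh\lambda x}\,
q_\lambda(dx) .
\]
The atom of $q_\lambda$ does not contribute. Since
$1-|\tanh\lambda x|\ge e^{-2\lambda|x|}$ and the tails are Gaussian,
$|\partial_\lambda\Gamma_\lambda|\le C$ uniformly in $\mu$. Next, $\chi$
is the conditional covariance of $\Phi(\tau_R)$ and $\tau_e$. Writing
$\osc\Phi=\max\Phi-\min\Phi$, we get
\[
|\chi|\le\osc\Phi\le A\prod_{e'\in\partial R}(1-|t_{e'}|)^{-2} .
\]
Given the data in $\E'$, the couplings in $\partial R$ have density at
most $2^{|F|}$ with respect to the product of their laws $q$. The
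Gaussian tails then give $\E[\chi^2]\le C\alpha_v$, which proves (i).

(ii) Let $\Pi$ be the product of $1+t_e\tau_e$ over the bonds of $F$ not
incident to $v$. The covariance in (ii) equals $\Psi/\E'[\Pi]^2$, where
\[
\Psi=\E'[\Pi]\,\E'[X\tau_a\tau_b\Pi]-\E'[X\Pi]\,\E'[\tau_a\tau_b\Pi] .
\]
We have $\E'[\Pi]\le2^{|F|}$. By Eq.~(\ref{eq:channel}), the conditional
law of the $t_e$ dominates $c$ times Lebesgue measure on the small cube.
The conditional mean square of the covariance is thus at least
$c\|\Psi\|^2$. It remains to show that $A\le C\|\Psi\|$.

Call a partition $R\setminus\{v\}=R_1\cup R_2$ admissible if both parts
are connected, $a\in R_1$, and $b\in R_2$. Given $s$, let $s'$ be $s$
with $R_1$ reversed. Evaluate $\Psi$ at $t_e=s_e$ for the $n$ bonds
inside $R_1$ or inside $R_2$, and at $t_e=0$ for the bonds between them.
Only the four configurations $\pm s,\pm s'$ of $R\setminus\{v\}$ then
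contribute. With $\kappa=2^{\,n+2-|R|}$ we have
\begin{align*}
\E'[\Pi]&=\kappa\,(Z_s+Z_{s'}),\\
\E'[\tau_a\tau_b\Pi]&=\kappa\,s_as_b\,(Z_s-Z_{s'}),
\end{align*}
and the same formulas hold with $X$ inserted. Hence
$\Psi=2\kappa^2s_as_b\,\Omega_{ss'}$. Connectedness gives $n\ge|R|-3$, so
$\kappa\ge1/2$ and $\|\Omega_{ss'}\|\le2\|\Psi\|$. On the small cube
$c\le Z_s\le C$, and there
\begin{equation}
|\Phi(s)-\Phi(s')|\le C\|\Psi\| .
\label{eq:step}
\end{equation}

These reversals generate the reversal of any single site
$u\in R\setminus\{v\}$, up to a global sign. Indeed, the graph
$R\setminus\{v\}$ stays connected when any one site is removed. For $u=a$
or $u=b$ we may therefore take $\{u\}$ as one of the parts. For any other
$u$, Menger's theorem provides a self-avoiding path from $a$ to $b$
through $u$ in this graph. Delete $u$ from the path and grow the two
pieces into disjoint connected sets that cover $R\setminus\{v,u\}$. The
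site $u$ can be attached to either set. This gives two admissible
partitions whose reversals differ only at $u$.

Applying Eq.~(\ref{eq:step}) at most $2|R|$ times gives
$\osc\Phi\le C\|\Psi\|$ on the small cube. Hence
$|\Omega_{ss'}|\le C\|\Psi\|$ there for all pairs $s,s'$, and
$A\le C\|\Psi\|$ by equivalence of norms.

(iii) Include in $\Pi$ the $2d-1$ bonds at $v$ other than $va$, and
define $\tilde\Psi$ like $\Psi$, with $\tau_v\tau_a$ in place of
$\tau_a\tau_b$. Setting $t_{vb}=1$ and the other new variables to zero
forces $\tau_v=\tau_b$ and turns $\tilde\Psi$ into $\Psi$. Thus
$\|\tilde\Psi\|\ge\|\Psi\|\ge cA$. On the small cube all couplings have
modulus at most $1$, and $|y_v|\le H_0$ holds independently with
probability above $1/2$. Integrating as in (ii) proves (iii).
\end{pf}

\begin{lemma}
\label{lem:compare}
Let $0\le\epsilon\le1$. Suppose that in every mixed data set, reducing a
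cell $v$ drawn with parameter $\lambda$ lowers $G$ by at least
$\epsilon\alpha_v$. Let $D_{\rm red}$ be the data set with parameter
$\lambda$ everywhere and all cells reduced. Then
\[
G(D_{\rm red})\le G_{\lambda-c\epsilon} .
\]
\end{lemma}

\begin{pf}
Give each ordinary bond and each cell an independent label, equal to $1$
with probability $\xi$ and to $0$ otherwise. Objects labeled $1$ are
drawn with $\lambda'$ and are not reduced. Objects labeled $0$ are drawn
with $\lambda$ and, if they are cells, are reduced. Let a bar denote the
average over labels. Then $\bar G(0)=G(D_{\rm red})$ and
$\bar G(1)=G_{\lambda'}$.

The derivative $\bar G'(\xi)$ is the sum over objects of the mean change
of $G$ when that label goes from $0$ to $1$. For a cell, first undo the
reduction and then switch its $2d$ bonds one at a time. The hypothesis
and Lemma~\ref{lem:local}(i) bound the total change below by
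$[\epsilon-C(\lambda-\lambda')]\alpha_v$. Assign each ordinary bond to a
box $R_v$ that contains it. A box receives a bounded number of bonds,
each of which contributes at least $-C(\lambda-\lambda')\alpha_v$.
Therefore
\[
\bar G'(\xi)\ge\left[\epsilon-C(\lambda-\lambda')\right]
\sum_v\bar\alpha_v .
\]
This is nonnegative for $\lambda'=\lambda-c\epsilon$ with $c$ small.
\end{pf}

\subsection{Zero-temperature reduction}
\label{sec:zero}

A bond that outweighs everything else acting on one of its ends is
satisfied in every ground state. Newman and Stein call such bonds
supersatisfied \cite{newman:01}. The ground state does not depend on the
magnitude of such a bond, although the magnitude carries information
about $\tau$.

Put $x_0=2d+H_0$. If $\mathcal B_v$ occurs and $|x_{va}|\ge x_0$, the
reduction replaces $x_{va}$ by $x_0\operatorname{sgn}x_{va}$. Otherwise
it leaves the cell unchanged. On $\mathcal B_v$, apply
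Lemma~\ref{lem:gain} with $D=D_{va}$, $W=x_{va}$, and $Q=q_\lambda$. We
have $V\ge c$, because on $[x_0,x_0+1]$ the clipped value is constant,
while the slope of $\tanh\lambda x$ and the density of $q_\lambda$ are
bounded below. By Lemma~\ref{lem:local}(iii), Lemma~\ref{lem:compare}
applies with $\epsilon=c$.

Let $f'$ be $\langle S_iS_j\rangle$ computed from the clipped couplings.
In both systems, a clipped bond exceeds the sum of the moduli of the
other couplings and of the field at its center by at least $1$. It is
therefore violated with thermal probability at most $e^{-2\beta}$. There
are at most $N/16$ such bonds, and the two Gibbs measures coincide when
conditioned on all of them being satisfied. Hence
$|f-f'|\le Ne^{-2\beta}$. Since $f'$ is a function of $D_{\rm red}$,
Eq.~(\ref{eq:cs}) gives
\begin{equation}
\left|\av{\langle S_iS_j\rangle}\right|
\le\sqrt{G_{\lambda-c}}+Ne^{-2\beta} .
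\label{eq:pair0}
\end{equation}

\subsection{Finite-temperature reduction}
\label{sec:finite}

Suppose that all couplings at $v$ vanish except possibly $x_1=x_{va}$ and
$x_2=x_{vb}$. This event has probability at least $\rho^{2d-2}$ and is
independent of $\tau$ and of the remaining data. On it, $S_v$ can be
summed out by the decoration transformation \cite{fisher:59}:
\[
\cosh\beta(x_1S_a+x_2S_b+y_v)\propto
e^{\beta(kS_aS_b+u_aS_a+u_bS_b)} .
\]
Here
\begin{equation}
k=\frac1{4\beta}\ln
\frac{\cosh2\beta(x_2+x_1)+\cosh2\beta y_v}
     {\cosh2\beta(x_2-x_1)+\cosh2\beta y_v} ,
\label{eq:k}
\end{equation}
and $|u_a|,|u_b|\le|y_v|$ because $\ln\cosh$ is even and has slope at
most $1$. The reduction records that the event occurred and replaces
$W=(x_1,x_2,y_v,y_a,y_b)$ by
\begin{equation}
Y=(k,\;y_a+u_a,\;y_b+u_b) .
\end{equation}
Off the event it leaves the cell unchanged. Since $i$ and $j$ are not
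centers, $f$ is exactly a function of $D_{\rm red}$.

Averaging Eq.~(\ref{eq:channel}) over $\tau_v$ shows that $W$ satisfies
the hypothesis of Lemma~\ref{lem:gain} with $D=D_v$,
$\sigma=\tau_a\tau_b$, and
\begin{equation}
\theta=\tanh\lambda x_1\,\tanh\lambda x_2 .
\end{equation}
Under $Q$ the five entries of $W$ are independent, with law $q_\lambda$
for the couplings and the original Gaussian law for the fields. On the
Nishimori line $\theta=\tanh\beta k$, so the reduction loses nothing.
Anywhere else $Y$ fails to determine $\theta$, by an amount that is
estimated in the Appendix.

\begin{lemma}
\label{lem:variance}
For $\beta_0\le\beta<\infty$ and $H\le H_0$, the quantity (\ref{eq:V})
for this reduction satisfies $V\ge c\Delta$.
\end{lemma}

By Lemmas~\ref{lem:gain}, \ref{lem:local}(ii), and \ref{lem:variance},
Lemma~\ref{lem:compare} applies with $\epsilon=c\rho^{2d-2}\Delta$.
Equation~(\ref{eq:cs}) then gives
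\begin{equation}
\left|\av{\langle S_iS_j\rangle}\right|\le\sqrt{G_{\lambda'}},
\qquad \lambda'=\lambda-c\rho^{2d-2}\Delta .
\label{eq:pairT}
\end{equation}
The constant does not depend on $\beta$, so the bound extends to $T=0$.

\section{Results}
\label{sec:results}

We begin at zero temperature, where no dilution is needed.

\begin{theorem}
\label{thm:zero}
For every $p\in[p_0,1]$,
\begin{equation}
M_L(\lambda,\beta,H)\le\sqrt{M_L^*(\lambda-c)}+Ne^{-2\beta} .
\label{eq:thm0}
\end{equation}
Consequently there is a $J_1<J_*$ such that the system is not FM at $T=0$
for any $J>J_1$ and any $H_r\ge0$.
\end{theorem}

\begin{pf}
Average Eq.~(\ref{eq:pair0}) over $i$ and $j$ and use the concavity of
the square root. For the consequence, take
$[\lambda_-,\lambda_+]=[\lambda_*/2,2\lambda_*]$ and let
$\beta\to\infty$ at fixed $L$. If $H\le H_0$ and
$\lambda_*\le\lambda<\lambda_*+c$, the right side then tends to zero as
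$L\to\infty$. Smaller $\lambda$ are covered by Eq.~(\ref{eq:nishimori})
and larger $H$ by the Appendix.
\end{pf}

For $J_1<J<J_*$ and $H_r=0$, the system is thus disordered at high
temperature, FM at $T=J^2/J_0$, and without FM order at $T=0$. With $d=3$
and $p=1$, this is the reentrance indicated by the estimates $1.63(1)$
and $1.65$ of Ref.~\cite{andresen:17}. The zero-temperature and
multicritical thresholds differ in every $d\ge2$, in contrast to the
vertical boundary of the Sherrington-Kirkpatrick model \cite{pei:26}.

We turn next to the field dependence at arbitrary temperature. Let
$H_c(J)$ be the supremum of the values of $H_r$ for which the system is
FM at some $T\ge0$.

\begin{theorem}
\label{thm:diluted}
Let $p<1$. Then, at every temperature including $T=0$,
\begin{equation}
M_L(\lambda,\beta,H)\le
\sqrt{M_L^*\big(\lambda-c(1-p)^{2d-2}\Delta\big)} .
\label{eq:thmT}
\end{equation}
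Set $J_0=1$. There are constants $C_p,\delta_p>0$, depending only on $d$
and $p$, such that for $0<J^{-1}-J_*^{-1}<\delta_p$
\begin{equation}
H_c(J)\le C_p\left(J^{-1}-J_*^{-1}\right)^{1/4} ,
\label{eq:Hc}
\end{equation}
and FM order at any field strength requires
\begin{equation}
\left|T-J^2\right|\le C_p\left(J^{-1}-J_*^{-1}\right)^{1/2} .
\label{eq:window}
\end{equation}
\end{theorem}

\begin{pf}
Equation~(\ref{eq:thmT}) is the average of Eq.~(\ref{eq:pairT}) over $i$
and $j$, with $\rho=1-p$. Take
$[\lambda_-,\lambda_+]=[\lambda_*/2,2\lambda_*]$ and suppose that the
system is FM. Then $H<H_0$ and $\beta>\beta_0$, and Eq.~(\ref{eq:thmT})
shows that the Nishimori line is FM at the shifted value of $\lambda$.
Hence
\begin{equation}
c(1-p)^{2d-2}\Delta\le\lambda-\lambda_* .
\end{equation}
When $\lambda-\lambda_*$ is small this forces $\Delta<1$, so that
$(\beta-\lambda)^2+H^4\le C(1-p)^{2-2d}(\lambda-\lambda_*)$. Substituting
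$\lambda=1/J$, $\beta=J/T$, and $H=H_r/J$ gives both bounds.
\end{pf}

For every $J<J_*$ the zero-field system is FM at $T=J^2/J_0$. Given any
ratio $\eta>0$, Theorem~\ref{thm:diluted} therefore provides an interval
of bond disorder on which the system is a ferromagnet in zero field, yet
has no FM order at any temperature once $H_r>\eta J_0$. In $d=2$ this is
the familiar Imry-Ma instability. In $d\ge3$ it is the disordering by
weak fields proposed in Refs.~\cite{andresen:13,andresen:17}. Since $p$
can be arbitrarily close to $1$, the effect does not rely on proximity to
a percolation threshold.

For $p=1$ no coupling vanishes exactly. At positive temperature, however,
correlations are analytic in each coupling, so they barely distinguish
the Gaussian law from a suitable law with an atom at zero.

\begin{theorem}
\label{thm:undiluted}
Let $p=1$ and $\Lambda=(1+\min\{\beta,\ln N\})\ln N$. Then
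\begin{equation}
M_L(\lambda,\beta,H)\le
\sqrt{M_L^*\big(\lambda-c\Delta/\Lambda^{2d-2}\big)}+\frac1N .
\label{eq:thmL}
\end{equation}
\end{theorem}

\begin{pf}
For $\beta\ge\ln N$ this follows from Eq.~(\ref{eq:thm0}) and the
monotonicity of $M_L^*$. For $\beta<\ln N$, let $\tilde P_\lambda$ be the
law (\ref{eq:law}) with
\[
w(x)=1-\frac{\sin nx}{2nx}\in\left[\tfrac12,\tfrac32\right] .
\]
Its atom is
\[
\rho_\lambda=\int\phi(x-\lambda)\frac{\sin nx}{2nx}\,dx
=\frac1{4n}\int_{-n}^ne^{-\omega^2/2}\cos\omega\lambda\,d\omega .
\]
The last integral tends to $\sqrt{2\pi}\,e^{-\lambda^2/2}$ uniformly in
$\lambda$. We may thus take $\rho=c/n$ for $n\ge C$.

As a function of one coupling $x$, a thermal correlation has the form
\[
g(x)=\frac{A_+e^{\beta x}+A_-e^{-\beta x}}
          {B_+e^{\beta x}+B_-e^{-\beta x}},\qquad |A_\pm|\le B_\pm .
\]
Taking the real part of the denominator shows that $g$ is analytic, with
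$|g|\le\sqrt2$, in the strip
$|{\rm Im}\,x|\le\eta=\pi/[4(1+\beta+\lambda_+)]$. The same holds on the
Nishimori line. Replacing the Gaussian law of $x$ by $\tilde P_\lambda$
changes the mean of $g$ by
\[
\frac1{2n}\int\phi(x-\lambda)\,\frac{g(0)-g(x)}{x}\,\sin nx\,dx .
\]
The difference quotient is analytic in the strip. Write $\sin nx$ in
terms of $e^{\pm inx}$ and shift the contours to ${\rm Im}\,x=\pm\eta$.
This bounds the change by $Ce^{-n\eta}/(n\eta)$.

Choose $n=\lceil C\Lambda\rceil$ with $C$ large, and replace the laws of
the $dN$ bonds one at a time. Every averaged correlation then changes by
at most $1/(4N^2)$. Apply Eq.~(\ref{eq:pairT}) to $\tilde P_\lambda$ and
return to the Gaussian law on both sides. With
$\lambda'=\lambda-c\Delta/n^{2d-2}$ we obtain
\[
\left|\av{\langle S_iS_j\rangle}\right|
\le\sqrt{G_{\lambda'}+\frac1{4N^2}}+\frac1{4N^2}
\le\sqrt{G_{\lambda'}}+\frac1N .
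\]
Averaging over $i$ and $j$ completes the proof.
\end{pf}

To read Eq.~(\ref{eq:thmL}) as a bound on the field, pick any level
$m_0>0$, which may depend on $L$. Let
$\lambda_L=\inf\{\lambda:M_L^*(\lambda)\ge m_0^2\}$ be the corresponding
finite-size threshold on the Nishimori line. Then $M_L\ge m_0+1/N$ is
possible only if $\Delta\le C\Lambda^{2d-2}(\lambda-\lambda_L)$. For the
three-dimensional model of Ref.~\cite{andresen:17} this gives
\begin{equation}
\min\{1,H\}\le C(1+\beta)\,(\ln L)\,(\lambda-\lambda_L)^{1/4} .
\end{equation}
At fixed positive field and temperature, the shift of $\lambda$ in
Eq.~(\ref{eq:thmL}) is of order $(\ln L)^{-4}$. For large $L$ it exceeds
any critical window whose width is a negative power of $L$.

\section{Discussion}
\label{sec:discussion}

Reference~\cite{andresen:17} presented the disordering of a frustrated
short-range ferromagnet by weak random fields, and its reentrance, as
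numerical findings, and explained the former by droplet scaling. We have
proved reentrance for that model. We have proved disordering by weak
fields, at all temperatures at once and with a power-law bound, for
arbitrarily weak dilutions of it. For the undiluted model we have proved
the corresponding finite-size inequality.

The proofs use neither the droplet picture nor replica symmetry breaking,
and they do not require a spin-glass phase to exist. Near $J_*$, the
couplings contain barely enough information to single out the FM
configuration. The Gibbs measure on the Nishimori line uses all of it.
The reductions of Secs.~\ref{sec:zero} and \ref{sec:finite} identify a
part that other Gibbs measures leave unused. This viewpoint also explains
the exponent in Eq.~(\ref{eq:Hc}). The effective coupling (\ref{eq:k}) is
even in the field, so it is perturbed at order $H_r^2$, and the
information lost is quadratic in that perturbation.

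Several questions are not settled here. Our bounds are upper bounds with
constants that we have not tried to make realistic, and we do not claim
that the exponent $1/4$ is sharp. They neither confirm nor contradict the
exponent $0.466$ of Refs.~\cite{andresen:13,andresen:17}, which concerns
the zero-temperature boundary; by Theorem~\ref{thm:zero}, that boundary
ends at a point different from $J_*$. We have not shown that $H_c(J)$
stays positive all the way to $J_*$ in $d\ge3$. For $p=1$ and $T>0$, the
shift in Theorem~\ref{thm:undiluted} vanishes as $L\to\infty$, so
Eq.~(\ref{eq:Hc}) remains open for the infinite undiluted system.
Finally, the method gives no information on the order of the transition
or on the glassy domains proposed for the disordered phase.

\section{Appendix}

\subsection{High temperature or strong field}

We use the disagreement-percolation theorem of van den Berg and Maes
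\cite{vandenberg:94}. For a nearest-neighbor Gibbs measure, let $\pi_u$
be the largest total variation distance between two conditional laws of
$S_u$ given its neighbors. Open each site $u$ independently with
probability $\pi_u$. The theorem states that the laws of $S_i$ under any
two boundary conditions on a box differ in total variation by at most the
probability $\Theta_i$ that an open path joins $i$ to the boundary.

With $\Sigma_u=\sum_{e\ni u}|x_e|$ we have
\[
\pi_u\le\tfrac12\left[\tanh\beta(y_u+\Sigma_u)
-\tanh\beta(y_u-\Sigma_u)\right] .
\]
The right side is at most $\beta\Sigma_u$, and its integral over
$y_u\in\mathbb R$ is $2\Sigma_u$. Hence
$\av{\pi_u}\le2d(1+\lambda_+)\min\{\beta,1/H\}$. By
Eq.~(\ref{eq:cutoffs}) this is at most $(2d)^{-2}/2$ if
$\beta\le\beta_0$ or $H\ge H_0$. The $\pi_u$ at sites of equal parity are
independent. For a box of radius $r$ centered at $i$, a sum over
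self-avoiding paths with $r$ sites gives $\av{\Theta_i}\le2^{-r/2}$.

Let $\psi_i$ be the midpoint of the range of $\langle S_i\rangle$ over
the boundary conditions on this box. If the boxes around $i$ and $j$ are
disjoint and not adjacent, conditioning on the spins outside them gives
$|\langle S_iS_j\rangle-\psi_i\psi_j|\le\Theta_i+\Theta_j$. The function
$\psi_i$ is odd in the fields of its own box, on which $\psi_j$ does not
depend, so $\av{\psi_i\psi_j}=0$. Thus $\limsup_LM_L\le2^{1-r/2}$ for
every $r$, and the system is not FM. For $H\ge H_0$ the estimate is
uniform in $\beta$ and includes $T=0$. Taking $\beta=\lambda$ small shows
that $\lambda_*>0$.

\subsection{Order on the Nishimori line}

This is the usual Peierls argument for random bonds; compare
Ref.~\cite{horiguchi:82}. Discarding data lowers $G$, so it suffices to
treat a box with free boundaries. If $S_i\ne S_j$, some minimal cut
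$\gamma$ separating $i$ from $j$ has opposite spins across each of its
bonds. Reversing one side shows that this event has thermal probability
at most
\[
\min\big\{1,e^{-2\lambda\sum_{e\in\gamma}x_e}\big\}
\le e^{-\lambda\sum_{e\in\gamma}x_e} ,
\]
whose disorder average is $(1-p+pe^{-\lambda^2/2})^{|\gamma|}$. By the
standard contour count, the number of such cuts with $n$ bonds is at most
$C_d^{\,n}$, with $C_d$ depending only on $d$. For $p$ close to $1$ and
$\lambda$ large, the sum over cuts is below $1/4$. Then
$G_\lambda\ge1/2$ for all $i$, $j$, and $L$, so $\lambda_*<\infty$.

\subsection{Proof of Lemma~\ref{lem:variance}}

Write $y_v=Hz$ with $z$ standard normal. Put $z_0=1/(4H_0)$ and
\[
B=\{1\le x_1\le2,\;\;3\le x_2\le4,\;\;z_0\le z\le2z_0\} .
\]
On $B$ we have $0\le y_v\le\min\{1/2,H\}$, and $(x_1,x_2,z)$ has density
at least $c$ under $Q$. For $H>0$, given a point of $B$, the vector
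$(y_a+u_a,y_b+u_b)/H$ is Gaussian with unit covariance and mean in
$[-1,1]^2$. Its density on $[-1,1]^2$ is therefore at least $c$. Fixing
its value and integrating over that square gives
\begin{equation}
V\ge c\inf_g\int_B\left[\theta-g(k)\right]^2dx_1\,dx_2\,dz .
\label{eq:VB}
\end{equation}
For $H=0$ this holds directly.

Let $U_\pm=\cosh2\beta(x_2\pm x_1)+\cosh2\beta y_v$, and write
$\partial_1,\partial_2$ for the derivatives in $x_1,x_2$.
Equation~(\ref{eq:k}) gives
\begin{align*}
\partial_{1,2}k&=\frac{\sinh2\beta(x_2+x_1)}{2U_+}
\pm\frac{\sinh2\beta(x_2-x_1)}{2U_-},\\
\partial_zk&=\frac H2\sinh(2\beta Hz)
\left(\frac1{U_+}-\frac1{U_-}\right) .
\end{align*}
On $B$ we have $x_2\pm x_1\ge1>y_v$. Hence
$\frac12\tanh2\beta_0\le\partial_1k\le1$, $|\partial_2k|\le1$, and
$|\partial_zk|\le H_0$. We may thus use $(k,x_2,z)$ as coordinates. The
image of $B$ contains a cube of side $c$, and $dx_1\ge dk$. A function
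whose derivative has modulus at least $\gamma$ on an interval of length
$l$ has squared $L^2$ distance at least $\gamma^2l^3/12$ from the
constants. Applying this in Eq.~(\ref{eq:VB}), along the $z$ direction or
the $x_2$ direction at fixed $k$, yields
\begin{equation}
V\ge c\max\Big\{\inf_B\theta_z^2,\;\inf_B\theta_2^2\Big\} ,
\label{eq:Vslopes}
\end{equation}
where the derivatives of $\theta$ in the new coordinates are
\[
\theta_z=-\partial_1\theta\,\frac{\partial_zk}{\partial_1k},\qquad
\theta_2=\partial_2\theta-\partial_1\theta\,
\frac{\partial_2k}{\partial_1k} .
\]
Both $\partial_1\theta$ and $\partial_2\theta$ are at least $c$ on $B$.

To evaluate $\theta_2$, put $\sh_n=\sinh2\beta x_n$ and
$\ch_n=\cosh2\beta x_n$ for $n=1,2$, and $\ch_0=\cosh2\beta y_v$.
Equation~(\ref{eq:k}) is equivalent to
$\tanh2\beta k=\sh_1\sh_2/(\ch_1\ch_2+\ch_0)$, so
\[
\frac{\partial_2k}{\partial_1k}=\frac{\sh_1}{\sh_2}\,e^{r},\qquad
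e^{r}=\frac{\ch_1+\ch_0\ch_2}{\ch_2+\ch_0\ch_1} .
\]
Define $\ell(\beta)=\ln(\sinh2\beta x_2/\sinh2\beta x_1)$. Then
$\partial_1\theta/\partial_2\theta=e^{\ell(\lambda)}$, and
\[
\theta_2=\partial_2\theta\,(1-e^{\Xi}),\qquad
\Xi=\ell(\lambda)-\ell(\beta)+r .
\]
In particular, $|\theta_2|\ge c\min\{1,|\Xi|\}$. Since $\ch_2\ge\ch_1$
and $\ch_0\ge1$,
\[
0\le r\le\ln\ch_0\le\min\{\beta,\,2\beta^2H^2\} .
\]

On $B$ we have $\ell(\lambda)\le C$ and
$\ell(\beta)\ge2\beta(x_2-x_1)\ge2\beta$. Thus $\Xi\le C-\beta\le-1$ for
$\beta$ above a constant $\beta_1$, and Eq.~(\ref{eq:Vslopes}) gives
$V\ge c\ge c\Delta$.

Now let $\beta_0\le\beta\le\beta_1$. Then $1/U_--1/U_+\ge c$ and
$\sinh(2\beta Hz)\ge cH$. Hence $|\theta_z|\ge cH^2$, and
\begin{equation}
V\ge cH^4 .
\label{eq:VH}
\end{equation}
The function $\zeta(u)=u\coth u$ is convex, with $\zeta'(u)>0$ for $u>0$.
Therefore, for every $s>0$,
\[
\ell'(s)=\frac{\zeta(2sx_2)-\zeta(2sx_1)}{s}\ge2\zeta'(2s) ,
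\]
which is at least $c$ for $s\ge\min\{\beta_0,\lambda_-\}$. It follows
that $|\Xi|\ge c_1|\beta-\lambda|-C_1H^2$ on $B$, for constants $c_1$ and
$C_1$. If $c_1|\beta-\lambda|\ge2C_1H^2$, then Eq.~(\ref{eq:Vslopes})
gives $V\ge c\min\{1,(\beta-\lambda)^2\}$. Otherwise the same bound
follows from Eq.~(\ref{eq:VH}). Combining it with Eq.~(\ref{eq:VH})
proves $V\ge c\Delta$. \hfill$\square$

\begin{thebibliography}{99}

\bibitem{edwards:75} S.~F. Edwards and P.~W. Anderson, J. Phys. F
\textbf{5}, 965 (1975).

\bibitem{imry:75} Y.~Imry and S.-K. Ma, Phys. Rev. Lett. \textbf{35},
1399 (1975).

\bibitem{aizenman:90} M.~Aizenman and J.~Wehr, Commun. Math. Phys.
\textbf{130}, 489 (1990).

\bibitem{bricmont:88} J.~Bricmont and A.~Kupiainen, Commun. Math. Phys.
\textbf{116}, 539 (1988).

\bibitem{ding:24a} J.~Ding and Z.~Zhuang, Commun. Pure Appl. Math.
\textbf{77}, 37 (2024).

\bibitem{ding:24b} J.~Ding, Y.~Liu, and A.~Xia, Invent. Math.
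\textbf{238}, 247 (2024).

\bibitem{soares:94} R.~F. Soares, F.~D. Nobre, and J.~R.~L. de~Almeida,
Phys. Rev. B \textbf{50}, 6151 (1994).

\bibitem{migliorini:98} G.~Migliorini and A.~N. Berker, Phys. Rev. B
\textbf{57}, 426 (1998).

\bibitem{silevitch:07} D.~M. Silevitch, D.~Bitko, J.~Brooke, S.~Ghosh,
G.~Aeppli, and T.~F. Rosenbaum, Nature \textbf{448}, 567 (2007).

\bibitem{andresen:13} J.~C. Andresen, C.~K. Thomas, H.~G. Katzgraber, and
M.~Schechter, Phys. Rev. Lett. \textbf{111}, 177202 (2013).

\bibitem{andresen:17} J.~C. Andresen, H.~G. Katzgraber, and M.~Schechter,
Phys. Rev. B \textbf{96}, 214414 (2017), arXiv:1706.07904.

\bibitem{nishimori:81} H.~Nishimori, Prog. Theor. Phys. \textbf{66}, 1169
(1981).

\bibitem{nishimori:01} H.~Nishimori, \emph{Statistical Physics of Spin
Glasses and Information Processing} (Oxford University Press, 2001).

\bibitem{sun:26} X.~Sun, Z.-Q. Wan, S.-K. Jian, and H.~Yao, \emph{Phase
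transitions in mismatched Bayesian inference for the Ising model},
arXiv:2610.36041.

\bibitem{nishimori:25} H.~Nishimori, \emph{Instability of the
ferromagnetic phase under random fields in an Ising spin glass with
correlated disorder}, arXiv:2501.05658.

\bibitem{nishimori:86} H.~Nishimori, J. Phys. Soc. Jpn. \textbf{55}, 3305
(1986).

\bibitem{kitatani:92} H.~Kitatani, J. Phys. Soc. Jpn. \textbf{61}, 4049
(1992).

\bibitem{wang:03} C.~Wang, J.~Harrington, and J.~Preskill, Ann. Phys.
(N.Y.) \textbf{303}, 31 (2003).

\bibitem{picco:06} M.~Picco, A.~Honecker, and P.~Pujol, J. Stat. Mech.
P09006 (2006).

\bibitem{thomas:11} C.~K. Thomas and H.~G. Katzgraber, Phys. Rev. E
\textbf{84}, 040101(R) (2011).

\bibitem{ceccarelli:11} G.~Ceccarelli, A.~Pelissetto, and E.~Vicari,
Phys. Rev. B \textbf{84}, 134202 (2011).

\bibitem{carlson:90} J.~M. Carlson, J.~T. Chayes, L.~Chayes, J.~P.
Sethna, and D.~J. Thouless, J. Stat. Phys. \textbf{61}, 987 (1990).

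\bibitem{pei:26} Y.~R. Pei, \emph{Vertical and reentrant ferromagnetic
boundaries below the Nishimori point}, arXiv:2609.37479.

\bibitem{morita:04} S.~Morita, H.~Nishimori, and P.~Contucci, J. Phys. A
\textbf{37}, L203 (2004).

\bibitem{aizenman:91} M.~Aizenman and G.~Grimmett, J. Stat. Phys.
\textbf{63}, 817 (1991).

\bibitem{iba:99} Y.~Iba, J. Phys. A \textbf{32}, 3875 (1999).

\bibitem{abbe:20} E.~Abbe and E.~Boix-Adser\`a, \emph{An
information-percolation bound for spin synchronization on general
graphs}, arXiv:1806.03227.

\bibitem{polyanskiy:20} Y.~Polyanskiy and Y.~Wu, \emph{Application of
information-percolation method to reconstruction problems on graphs},
arXiv:1806.04195.

\bibitem{newman:01} C.~M. Newman and D.~L. Stein, Commun. Math. Phys.
\textbf{224}, 205 (2001).

\bibitem{fisher:59} M.~E. Fisher, Phys. Rev. \textbf{113}, 969 (1959).

\bibitem{vandenberg:94} J.~van~den Berg and C.~Maes, Ann. Probab.
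\textbf{22}, 749 (1994).

\bibitem{horiguchi:82} T.~Horiguchi and T.~Morita, J. Phys. A
\textbf{15}, L75 (1982).

\end{thebibliography}

\end{document}
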